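\documentclass[a4paper,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{Step #1.}}}

\begin{document}

\title[Optimal hypoellipticity for the Fokker-Planck operator]
{Optimal Global Hypoellipticity for the Fokker-Planck Operator and the
Helffer-Nier Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal exponent in the global hypoelliptic estimate for
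Fokker-Planck operators whose potential satisfies
$|\p^2V|\le C\br{\p V}^s$. It is $2/3$ for $s<4/3$, it drops to $1-s/2$
for $4/3\le s<2$, and no gain is left at $s=2$. We also disprove the
conjecture of Helffer and Nier that the Fokker-Planck operator and the
Witten Laplacian have compact resolvents simultaneously; it fails even
for a polynomial in two variables. We prove that it holds when
$|\p^2V|=o(|\p V|^2)$, and for every polynomial or convex potential that
is bounded from below.
\end{abstract}
\maketitle

\section{Introduction and main results}

Given a real potential $V$ on $\R^n$, the Fokker-Planck operator is
\[
 P=X+N,\qquad X=y\cdot\p_x-\p V(x)\cdot\p_y,\qquad
 N=-\Delta_y+\frac{|y|^2}4-\frac n2 ,
\]
acting on functions of the position $x\in\R^n$ and the velocity
$y\in\R^n$. We ask how much decay and regularity in $x$ one gains by
inverting $P$, and when the resolvent is compact. Write $\norm\cdot$ for
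the norm of $L^2(\R^{2n})$, and put $\br\cdot=(1+|\cdot|^2)^{1/2}$,
$f=\br{\p V}$ and $\Lambda=(1-\Delta_y+|y|^2)^{1/2}$.

\begin{theorem}\label{main}
Let $0\le s<2$, and let $V\in C^2(\R^n)$ satisfy
\begin{equation}\label{H}
 |\p^2V(x)|\le C_0f(x)^s,\qquad x\in\R^n .
\end{equation}
Put $\delta=\frac23$ if $s<\frac43$, and $\delta=1-\frac s2$ if
$\frac43\le s<2$. Then for all $u\in C_0^\infty(\R^{2n})$,
\begin{equation}\label{est}
 \norm{f^\delta u}+\norm{\br{D_x}^\delta u}+\norm{\Lambda u}
 \le C\big(\norm{Pu}+\norm u\big).
\end{equation}
If $s<\frac43$, the same bound holds for $\norm{\Lambda^2u}+\norm{Xu}$.
\end{theorem}

The exponent is optimal in the whole range, so the jump at $s=4/3$ is
genuine.

\begin{theorem}\label{sharp}
Let $0\le s<2$ and $\delta'>\delta$. There are $n$ and
$V\in C^\infty(\R^n)$ satisfying \eqref{H} such that neither
$\norm{f^{\delta'}u}$ nor $\norm{\br{D_x}^{\delta'}u}$ is bounded by
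$C(\norm{Pu}+\norm u)$ on $C_0^\infty(\R^{2n})$. For $s\le\frac43$ the
dimension $n$ can be chosen arbitrarily.
\end{theorem}

\begin{remark}
At $s=4/3$ the proof still gives the exponent $2/3$ if $C_0$ is smaller
than a constant depending on $n$. For $4/3<s<2$ the dimension of our
example depends on $s$ and $\delta'$. Thus $1-s/2$ is the best exponent
valid in all dimensions; we do not determine the best one in each fixed
dimension.
\end{remark}

The study of such estimates for non-quadratic potentials goes back to
H\'erau-Nier \cite{HeN} and Helffer-Nier \cite{HN}. The closest earlier
result is due to Li \cite{L1}. Assuming \eqref{H} with $s<4/3$, he
bounded $\norm{f^{2/3}u}$ and $\norm{\br{D_x}^\tau u}$, where $\tau=2/3$
only for $s\le2/3$ and $\tau\to0$ as $s\to4/3$. Li-Zeng \cite{LZ}
obtained the same exponents in the presence of a magnetic field. For
$s=4/3$, Li \cite{L2} bounded $\norm{f^{1/16}u}$. He needed \eqref{H}
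only for the positive eigenvalues of the Hessian, a one-sided hypothesis
that we do not treat. Ben Said-Nier-Viola \cite{BNV} proved accurate
estimates for quadratic potentials, and Ben Said \cite{B1,B2} dealt with
certain polynomial and homogeneous ones. Our estimates use the multiplier
method, which \cite{L2} attributes to Lerner. The multipliers are
truncations of the operators $\p V\cdot y$ and $D_x\cdot D_y$ used in
\cite{L1}, and we localize in the size of $\p V$ without freezing
coefficients.

We turn to compactness, and take $V$ smooth. Helffer-Nier
\cite[Conjecture 1.2]{HN} conjectured that $P$ has a compact resolvent if
and only if the Witten Laplacian
\[
 \Delta^{(0)}_{V/2}=-\Delta_x+\tfrac14|\p V|^2-\tfrac12\Delta V
\]
has one, and they proved the ``only if'' part \cite[Theorem 1.1]{HN}.
The works above establish the converse in special cases; see
\cite[Remark 1.21]{ABL} for a recent account. In general it is false.

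\begin{theorem}\label{counter}
In each of the following cases $\Delta^{(0)}_{V/2}$ has a compact
resolvent and $P$ does not.
\begin{enumerate}
\item[(a)] $n=1$ and $V=x^2+\cos(x^3)$.
\item[(b)] $n=2$ and $V=x_1^2x_2^2-x_1^3x_2^3$.
\item[(c)] $n=3$ and, for any given $\eps>0$, $V$ is a suitable smooth
potential such that $V-|x|^2/2$ is bounded, $|\p V|\to\infty$, and
$|\p^2V|\le\eps|\p V|^2$ for large $|x|$. For this potential
\eqref{est} fails for every $\delta>0$.
\end{enumerate}
Adding $|x''|^2/2$ in further variables $x''$ gives examples in higher
dimensions.
\end{theorem}

\begin{theorem}\label{compact}
The Helffer-Nier conjecture holds for $V\in C^\infty(\R^n)$ in the
following cases.
\begin{enumerate}
\item[(a)] $|\p^2V|\le\varpi(f)f^2$, where $\varpi$ is bounded and
$\varpi(t)\to0$ as $t\to\infty$. The resolvents are then compact if and
only if $|\p V(x)|\to\infty$ as $|x|\to\infty$.
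\item[(b)] $V$ is bounded from below, and is a polynomial or is convex.
The resolvents are then compact if and only if $V(x)/|x|\to\infty$ as
$|x|\to\infty$.
\end{enumerate}
\end{theorem}

By Theorem \ref{counter}(c), one cannot replace $\varpi$ by a small
constant. By Theorem \ref{counter}(b), one cannot drop the lower bound
for polynomials.

Section \ref{s2} collects the basic inequalities. Theorem \ref{main} is
proved in Sections \ref{s3} and \ref{s4}, Theorem \ref{sharp} in Section
\ref{s5}, and the last two theorems in Section \ref{s6}. The Appendix
contains the argument from real algebraic geometry needed for
polynomials.

\section{Notation and regularity in the velocity variable}\label{s2}

\subsection{Notation}
The variables dual to $(x,y)$ are $(\xi,\eta)$, and $\br{\cdot,\cdot}$ is
the scalar product of $L^2$. We put $P_1=1+P$ and $H=|y|^2/2+V(x)$, so
that $XH=0$. On any Euclidean space, $\theta$ is a smooth cutoff with
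values in $[0,1]$, equal to $1$ on the unit ball and supported in the
ball of radius $2$. Positive constants $c,C$ may change from line to
line.

For smooth $V$, the closure of $P$ on $C_0^\infty(\R^{2n})$ is maximal
accretive \cite[Chapter 5]{HN}; we denote it again by $P$. Then $P_1$ is
invertible, and estimates such as \eqref{est} extend to the domain
$D(P)$.

\subsection{Regularity in the velocity variable}
Since $X$ is skew-symmetric and $1+N$ is comparable to $\Lambda^2$,
\begin{equation}\label{energy}
 \norm{\Lambda u}^2\le C\re\br{P_1u,u},\qquad
 \E(u):=\norm{\Lambda u}+\norm{\Lambda^{-1}Xu}\le C\norm{P_1u}.
\end{equation}
We shall also use the following inequality of \cite[Section 2.2]{L1},
which holds for every $V\in C^2$:
\begin{equation}\label{vel}
 \norm{\Lambda^2u}\le C\big(\norm{f^{2/3}u}+\norm{\br{D_x}^{2/3}u}
 +\norm{Pu}\big).
\end{equation}
From now until the end of Section \ref{s4}, $v$ is compactly supported,
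$C^1$ in $x$ and smooth in $y$.

\begin{lemma}\label{mult}
Let $R(x,y)$ be real and locally Lipschitz, with $|R|+|\p_yR|\le C$ and
$-XR\ge\varrho^2-C\br y^2$ almost everywhere. Then
\[
 \norm{\varrho v}^2\le2\re\br{Xv,Rv}+C\norm{\Lambda v}^2\le C\E(v)^2 .
\]
\end{lemma}

\begin{proof}
We have $2\re\br{Xv,Rv}=-\int(XR)|v|^2$ and
$\norm{\Lambda Rv}\le C\norm{\Lambda v}$.
\end{proof}

\section{Proof of Theorem \ref{main}: the weighted estimate}\label{s3}

\begin{proposition}\label{weight}
Let $\rho\in C^1([1,\infty))$ satisfy $1\le\rho(t)\le t^{1/3}$ and
$|t\rho'(t)|\le\rho(t)$. If $|\p^2V|\le C_0f^2/\rho(f)^2$, then
$\norm{\rho(f)u}\le C\E(u)$.
\end{proposition}

\begin{proof}
Write $\rho$ for $\rho(f(x))$, and set
\begin{equation}\label{R}
 R=\rho^2f^{-2}(\p V\cdot y)\,\theta(y/\rho).
\end{equation}
Since $\rho^3\le f$, both $R$ and $\p_yR$ are bounded. From
$|\p f|\le|\p^2V|$ and $|\p\rho|\le\rho|\p^2V|/f$ we get
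\[
 |\p_xR|\le C\rho^2f^{-2}|\p^2V||y|\le CC_0|y| .
\]
If $|y|\le\rho$, then $\p V\cdot\p_yR=\rho^2(1-f^{-2})\ge\rho^2-1$. If
$|y|\ge\rho$, then $|\p V\cdot\p_yR|\le C\rho^2\le C|y|^2$. Hence
$-XR\ge\rho^2-C\br y^2$ everywhere, and Lemma \ref{mult} applies.
\end{proof}

Taking $\rho(t)=t^{1-s/2}$ gives the weighted part of \eqref{est} for
$s\ge4/3$. For $s<4/3$ the next estimate is in \cite{L1}; the multiplier
\eqref{R} gives a short proof, which also covers small constants at
$s=4/3$.

\begin{proposition}\label{weight2}
Assume \eqref{H} with $s<4/3$, or with $s=4/3$ and $C_0$ small. Then
$\norm{f^{2/3}u}+\norm{\Lambda f^{1/3}u}\le C\norm{P_1u}$.
\end{proposition}

\begin{proof}
Take $\rho=f^{1/3}$ in \eqref{R}, and let $v=f^{1/3}u$. Then
$|P_1v-f^{1/3}P_1u|\le C_0f^{s-1}|y||v|$, so
\[
 |\br{P_1v,v}|+|\br{P_1v,Rv}|\le C\norm{P_1u}\norm{f^{2/3}u}
 +CC_0\norm{f^{s-2/3}u}\norm{\Lambda v}.
\]
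Also $|\br{(1+N)v,Rv}|\le C\norm{\Lambda v}^2$. Lemma \ref{mult} and
\eqref{energy} therefore yield
\[
 \norm{f^{2/3}u}^2+\norm{\Lambda v}^2\le
 C\norm{P_1u}^2+CC_0^2\norm{f^{s-2/3}u}^2,
\]
where $C$ depends only on $n$ and an upper bound for $C_0$. If $s=4/3$
and $C_0$ is small, the last term is absorbed on the left. If $s<4/3$, it
is absorbed up to $C\norm u^2$.
\end{proof}

\section{Proof of Theorem \ref{main}: regularity in the position}
\label{s4}

For $K\ge1$, let $w$ denote both the function $(K^2+|\xi|^2)^{1/2}$ and
the associated Fourier multiplier. No constant below depends on $K$.

\begin{lemma}\label{comm}
Let $\mu<1$, and suppose that $|\p^\alpha b(\xi)|\le Bw^{\mu-|\alpha|}$
for $|\alpha|\le n+2$. If $F$ is bounded and $L$-Lipschitz, then
$[b(D_x),F]$ has norm at most $CBLK^{\mu-1}$ on $L^2(\R^n)$.
\end{lemma}

\begin{proof}
Decompose $b=\sum_{k\ge0}b_k$ smoothly, with $b_k$ supported where $w$ is
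comparable to $\lambda_k=2^kK$. The convolution kernel of $b_k(D_x)$ is
bounded by $CB\lambda_k^{\mu+n}(1+\lambda_k|z|)^{-n-2}$. Commuting with
$F$ multiplies it by a factor at most $L|z|$. By Young's inequality,
$[b_k(D_x),F]$ has norm at most $CBL\lambda_k^{\mu-1}$, and these bounds
are summable.
\end{proof}

\begin{lemma}\label{model}
Let $0<\kappa\le1/3$, and let $F(x)$ be a bounded $C^1$ vector field with
$|\p F|\le CK^{2-2\kappa}$. Put $X_F=y\cdot\p_x-F\cdot\p_y$. Then
\begin{equation}\label{m1}
 \norm{w^\kappa v}^2\le CK^{3\kappa-1}\norm{\Lambda^{-1}X_Fv}
 \norm{\Lambda v}+C\norm{\Lambda v}^2+K^{2\kappa}\norm v^2 .
\end{equation}
If $\kappa=1/3$, then also
\begin{equation}\label{m2}
 \norm{w^{2/3}v}^2\le C\norm{(1+X_F+N)v}^2+CK^{4/3}\norm v^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the Fourier multiplier with symbol
\[
 a(\xi,\eta)=w^{2\kappa-2}(\xi\cdot\eta)\,\theta(\eta/w^\kappa).
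\]
We have $|a|+|\p_\eta a|\le CK^{3\kappa-1}$. Hence $A$ and
$\Lambda A\Lambda^{-1}$ have norm at most $CK^{3\kappa-1}$. Treating
$|\eta|\le w^\kappa$ and $|\eta|\ge w^\kappa$ separately, we find
\[
 \xi\cdot\p_\eta a\ge w^{2\kappa}-K^{2\kappa}-C|\eta|^2 .
\]
Let $\beta\in\{0,1/3\}$. By Plancherel's theorem,
\[
 2\re\br{y\cdot\p_xv,w^{2\beta}Av}
 =\int w^{2\beta}(\xi\cdot\p_\eta a)|\hat v|^2 .
\]
For the force term, take the Fourier transform in $y$ only and fix
$\eta$. The symbol $w^{2\beta}a(\cdot,\eta)$ satisfies the hypothesis of
Lemma \ref{comm} with $\mu=2\beta+2\kappa-1\le1/3$ and $B=C|\eta|$. Its
commutator with $F\cdot\eta$ thus has norm at most $CK^{2\beta}|\eta|^2$,
and
\[
 |\re\br{F\cdot\p_yv,w^{2\beta}Av}|\le CK^{2\beta}\norm{\p_yv}^2 .
\]
Together these give
\begin{equation}\label{m3}
 \norm{w^{\kappa+\beta}v}^2\le2\re\br{X_Fv,w^{2\beta}Av}
 +C\norm{\Lambda w^\beta v}^2+K^{2\kappa}\norm{w^\beta v}^2 .
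\end{equation}
The case $\beta=0$ implies \eqref{m1}.

Now let $\kappa=\beta=1/3$ and $g=(1+X_F+N)v$. Substituting
$X_Fv=g-(1+N)v$ in \eqref{m3} gives
\begin{equation}\label{m4}
 \norm{w^{2/3}v}^2\le C\norm g\norm{w^{2/3}v}
 +C\norm{\Lambda w^{1/3}v}^2+CK^{4/3}\norm v^2 .
\end{equation}
By Lemma \ref{comm}, $[w^{2/3},F]$ has norm at most $CK$. Pairing $g$
with $w^{2/3}v$, we obtain
\[
 \norm{\Lambda w^{1/3}v}^2\le C\norm g\norm{w^{2/3}v}
 +CK\norm{\p_yv}\norm v .
\]
Since $K^{1/3}\norm{\p_yv}\le\norm{\Lambda w^{1/3}v}$, the last term may
be replaced by $CK^{4/3}\norm v^2$. Inserting the result in \eqref{m4}
proves \eqref{m2}.
\end{proof}

\subsection*{End of the proof of Theorem \ref{main}}
Let $\kappa=\min(\frac13,1-\frac s2)$, so that
$|\p^2V|\le C_0f^{2-2\kappa}$. Choose $\chi\in C_0^\infty((1/2,2))$ with
$\chi\ge0$ and $\sum_{j\ge0}\chi(2^{-j}t)=1$ for $t\ge1$. Put
$\chi_j=\chi(2^{-j}f)$ and $u_j=\chi_ju$, and let $1_j$ be the indicator
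of $\{2^{j-1}<f<2^{j+1}\}$.

At each point at most two of the $u_j$ are nonzero. For $0<\delta<1$,
the square of the $H^\delta$ seminorm is a multiple of
$\iint|u(x)-u(x')|^2|x-x'|^{-n-2\delta}dx\,dx'$. Therefore
\begin{equation}\label{glue}
 \norm{\br{D_x}^\delta u}^2\le C\sum_j\norm{\br{D_x}^\delta u_j}^2 .
\end{equation}
For each $j$ take $K=2^j$ and $F=\theta(f/2K)\p V$. Then
$|\p F|\le CK^{2-2\kappa}$, and
\[
 X_Fu_j=Xu_j=\chi_jXu+(y\cdot\p\chi_j)u,\qquad
 |\p\chi_j|\le CK^{1-2\kappa}1_j .
\]

Suppose $s\ge4/3$, so that $\delta=\kappa$. Since $\Lambda^{-1}y$ is
bounded,
\[
 K^{3\kappa-1}\norm{\Lambda^{-1}X_Fu_j}\le\norm{\chi_j\Lambda^{-1}Xu}
 +CK^\kappa\norm{1_ju}.
\]
Summing \eqref{m1} over $j$ and using \eqref{glue}, we get
$\norm{\br{D_x}^\kappa u}\le C\E(u)+C\norm{f^\kappa u}$. Proposition
\ref{weight} and \eqref{energy} then give \eqref{est}.

In the situation of Proposition \ref{weight2} we have $\kappa=1/3$.
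Summing \eqref{m2} instead, we get
\[
 \norm{\br{D_x}^{2/3}u}\le C\big(\norm{P_1u}+\norm{\Lambda f^{1/3}u}
 +\norm{f^{2/3}u}\big)\le C\norm{P_1u}.
\]
Finally \eqref{vel} bounds $\Lambda^2u$, and hence also $Xu=Pu-Nu$. \qed

\section{Proof of Theorem \ref{sharp}}\label{s5}

For $s<4/3$ take $V=|x|^2/2$ and let $M\to\infty$. Both of the functions
\[
 \theta\big(M^{1/3}(x-Me_1)\big)\theta(M^{-1/3}y),\qquad
 e^{iMx_1}\theta(x)\theta(M^{1/3}y)
\]
satisfy $\norm{Pu}\le CM^{2/3}\norm u$. The first has
$\norm{f^{\delta'}u}\ge cM^{\delta'}\norm u$, and the second has
$\norm{\br{D_x}^{\delta'}u}\ge cM^{\delta'}\norm u$. This settles the
case $s<4/3$.

For $s\ge4/3$ we let a beam of particles fall down a steep cliff, so
quickly that little of it is absorbed on the way. For $s>4/3$ we also
keep the beam in a trap at the foot of the cliff.

\subsection{Three lemmas}
We may assume $\delta'\le1$. If $s=4/3$, put $p=3/2$. Otherwise choose
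$3/2<p<1/(2-s)$ with $2p\delta'>1$. Then fix $0<\eps<1/2$ such that
\[
 1+12\eps<2p\delta',\qquad 4\eps<p(2-s),\qquad\text{and}\quad
 \eps<1-p(2-s)\ \text{ if }s>\tfrac43 .
\]
A constant $A\ge1$ will be fixed in Step II. The large parameter $m$ runs
through the powers of $2$, and we put
\[
 M=Am^p,\qquad r=m/M .
\]
Constants are independent of $m$.

\begin{lemma}\label{reduce}
Let $V$ satisfy \eqref{H}. Suppose that for all large $m$ there are a
real $u\in D(P)$, a number $E$ and a set
\[
 \T\subset\{|H-E|\le1,\ \ cM\le|\p V|\le CM,\ \ |y|^2\ge cm\}
\]
such that $\norm{P_1u}\le C$ and $\int_\T u^2\ge m^{-1-4\eps}$. Then
$\norm{f^{\delta'}u}$ and $\norm{\br{D_x}^{\delta'}u}$ both tend to
infinity.
\end{lemma}

\begin{proof}
The first claim follows from
$\norm{f^{\delta'}u}^2\ge cm^{2p\delta'-1-4\eps}$. For the second, choose
$e\in\{\pm e_1,\dots,\pm e_n\}$ and $\T'\subset\T$ such that
$e\cdot\p V\ge cM$ on $\T'$ and $\int_{\T'}u^2\ge cm^{-1-4\eps}$. Put
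$h=C'e/M$ and $J=\lceil C'm^{4\eps}\rceil$, with $C'$ large.

By \eqref{H}, $f^{1-s}$ is Lipschitz, and $J|h|=o(M^{1-s})$. So $\p V$
changes by $o(M)$ within distance $J|h|$ of a point of $\T'$. For
$1\le j\le J$, translation by $jh$ in $x$ therefore raises $H$ by more
than $2$ on $\T'$. Hence the sets $\T'+jh$ are pairwise disjoint.

By \eqref{energy}, $\int_{|y|^2\ge cm}u^2\le C/m$. So for some $j\le J$,
\[
 \int_{\T'+jh}u^2\le\frac C{mJ}\le\frac14\int_{\T'}u^2 .
\]
It follows that
\[
 cm^{-1-4\eps}\le\norm{u(\cdot+jh,\cdot)-u}^2
 \le C(J/M)^{2\delta'}\norm{\br{D_x}^{\delta'}u}^2 .
\]
Thus $\norm{\br{D_x}^{\delta'}u}^2\ge cm^{2p\delta'-1-12\eps}$.
\end{proof}

\begin{lemma}\label{pos}
If $u\in D(P)$ is real and $P_1u\ge0$, then $u\ge0$.
\end{lemma}

\begin{proof}
Let $u_-=\max(-u,0)$. For real $u\in C_0^\infty$, integration by parts
gives $-\br{P_1u,u_-}\ge\norm{u_-}^2$. This inequality passes to the
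closure.
\end{proof}

The last lemma places a harmonic region on a constant slope without
creating critical points. Let $n=2l+1$ and $x=(x_1,z_1,\dots,z_l)$ with
$z_j\in\R^2=\mathbb C$. For $\omega\in(0,\infty)^l$ put
$c_\omega=|\omega|^2/2$ and
\[
 \Gamma=\{x_1=c_\omega,\ |z_1|=\dots=|z_l|=1\},\qquad
 Q=-|\omega|^2+\tfrac12(x_1-c_\omega)^2+\tfrac12\sum_j\omega_j^2|z_j|^2 .
\]
The curve $(c_\omega,e^{i\omega_1t},\dots,e^{i\omega_lt})$ is a
trajectory of energy zero for the potential $Q$.

\begin{lemma}\label{plug}
There is $W_0\in C^\infty(\R^n)$, without critical points, such that
$W_0=Q$ near $\Gamma$ and $W_0=-x_1$ at distance at least $1/2$ from
$\Gamma$. Within that distance, $|W_0+c_\omega|\le1/2$.
\end{lemma}

\begin{proof}
Use the variables $(x_1,|z_1|,\dots,|z_l|)$, in which $\Gamma$ is a
point. There $-Q=c_\omega$ and $dQ\ne0$. So $-Q$ is the first component
of an orientation preserving local diffeomorphism fixing this point. Such
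a germ extends to a diffeomorphism $\Phi$ that is the identity outside
the ball of radius $1/2$ about the point \cite{Pal}. Take $W_0=-\Phi_1$.
\end{proof}

\subsection{The cliff}
Write $x=(x_1,x')$ and $y=(y_1,y')$.

\step{I} Choose a smooth nondecreasing $G$ on $(0,\infty)$ with
$G(t)=t^p$ for $t\le1/4$, $G(t)=1$ for $t\ge1/2$, and $G(t)\ge t^p$ for
$t\le1$. Let $U$ solve
\[
 U'=-MG(-U/m),\qquad U(0)=-1 .
\]
Where $U\ge-m/4$, the function $U$ does not depend on $m$. It reaches
$-m/2$ before some point $b_0$ independent of $m$, and from there on it
is affine with slope $-M$. Moreover $|U'|\ge1$ and
$|U''|\le C|U'|^{2-1/p}\le C|U'|^s$.

Place translates of the functions $U|_{[0,b_0+1]}$, one for each large
$m$, on disjoint intervals. Join their derivatives over long intervals on
which $\log|V_0'|$ has bounded slope. This gives $V_0\in C^\infty(\R)$
that satisfies \eqref{H} and agrees with each translate up to an additive
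constant.

For $s=4/3$ the potential is $V=V_0(x_1)$. For $s>4/3$ we shall modify it
on these intervals, but only where $U\le-m$. In what follows we work on
one interval, and normalize so that $V_0=U$ there.

\step{II} Let $H_1=y_1^2/2+U$ and $\ell=-U$. Let
$\phi(t)=e^{-1/(1-t^2)}$ for $|t|<1$ and $\phi(t)=0$ otherwise; then
$|\phi'|-\phi''\le C\phi$. For $\gamma>0$ define
\[
 \underline u=1_{y_1>0}\,\phi(H_1)\,b(\ell)\,\theta(x'/2)\theta(y'),
 \qquad b(\ell)=\ell^{-\gamma}b_1(\ell)\,b_2(\ell/m).
\]
Here $b_1$ increases smoothly from $0$ to $1$ on $[2,3]$, and $b_2$
decreases smoothly from $1$ to $0$ on $[7/8,1]$. On the support we have
$\ell\le y_1^2\le3\ell$ and $-U'\ge A\ell^{3/2}$. In particular
$\underline u\in C_0^\infty$.

Let $X^{(1)}$ and $N^{(1)}$ be the parts of $X$ and $N$ that act in
$(x_1,y_1)$. For $\ell\ge3$ we have $b'\le-\gamma b/\ell$, and so
$X^{(1)}\underline u\le-\gamma A\ell\,\underline u$. Also
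\[
 (1+N^{(1)})\phi(H_1)=-y_1^2\phi''-\phi'+(y_1^2/4+1/2)\phi
 \le C_2\ell\,\phi ,
\]
where $C_2$ is an absolute constant. Take $\gamma=\eps$, and fix
$A\ge\max(1,C_2/\eps)$. Then $(1+X^{(1)}+N^{(1)})\underline u\le0$ for
$\ell\ge3$.

For $\ell\le3$ this expression does not depend on $m$. The remaining part
of $P$ acts on the fixed factor $\theta(x'/2)\theta(y')$, and $\phi(H_1)b$
is bounded in $L^2(dx_1dy_1)$. So the positive part of $P_1\underline u$
is bounded in $L^2$.

Choose $g\in C_0^\infty$ with $g\ge\max(P_1\underline u,0)$ and
$\norm g\le C$, and let $u=P_1^{-1}g$. By Lemma \ref{pos},
$u\ge\underline u\ge0$. In particular
\begin{equation}\label{low}
 u\ge cm^{-\eps}\quad\text{on}\quad
 \Omega=\big\{\tfrac12\le\tfrac\ell m\le\tfrac78,\ y_1>0,\
 |H_1|\le\tfrac12,\ |x'|\le2,\ |y'|\le1\big\}.
\end{equation}
The set $\Omega$ has measure at least $crm^{-1/2}=cm^{1/2-p}$. For
$s=4/3$ this is $c/m$, so Lemma \ref{reduce} with $\T=\Omega$ completes
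the proof in that case.

\subsection{The trap}
Now let $s>4/3$. On the affine part of $U$ introduce the scaled variables
\[
 \tilde x=(\ell/m,\ x'/r),\qquad\tilde y=m^{-1/2}y,\qquad
 \tilde t=m^{1/2}t/r .
\]
A potential $V=mW(\tilde x)$ generates the motion
$d^2\tilde x/d\tilde t^2=-\p W$, and $U$ corresponds to $W=-\tilde x_1$.
In Steps III and IV we use these variables and omit the tildes.

\step{III} \emph{A lens.} Fix $\chi\in C_0^\infty((1,2))$ with $\chi\ge0$
and $\int\chi=6$. For large $\lambda$, add to $-x_1$ the function
\[
 \pi=\theta(\lambda^2x')\big(x_1-\tfrac12|\p S|^2\big),\qquad
 S=\tfrac{2\sqrt2}3x_1^{3/2}-\tfrac\lambda2\chi(x_1)|x'|^2 ,
\]
which is supported in $1<x_1<2$. We have $\p_{x_1}\pi=O(\lambda^{-2})$,
$\p\pi=O(1)$ and $\p^2\pi=O(\lambda^2)$.

For $|x'|\le\lambda^{-2}$ the potential is $-|\p S|^2/2$, so the graph
$y=\p S$ is invariant under the flow. On this graph $1\le\dot x_1\le3$
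inside the lens, and $\dot x'=-\lambda\chi x'$. A trajectory on the graph
therefore leaves the lens with $y'=0$, and with $|x'|$ multiplied by at
most $e^{-2\lambda}$.

In the same region the Hessian has operator norm at most
$(1+\sup\chi^2)\lambda^2$ when $\lambda$ is large. By Gronwall's lemma,
crossing the lens amplifies perturbations by at most $e^{C_1\lambda}$,
where $C_1\ge1$ does not depend on $n$.

We now choose
\[
 \zeta=e^{-\lambda}=m^{-\eps/(4C_1)},\qquad l\ge16C_1p/\eps,\qquad
 n=2l+1 .
\]
Take $\omega\in(0,\infty)^l$ with $c_\omega\ge4$ and
\begin{equation}\label{dioph}
 \operatorname{dist}(t\omega,2\pi\mathbb Z^l)\ge c\,t^{-2/l}
 \qquad(t\ge1).
\end{equation}
Almost every $\omega$ satisfies \eqref{dioph}, because $2/l>1/(l-1)$.
Let $W_0$ be as in Lemma \ref{plug}.

\step{IV} \emph{A guide into the harmonic region.} We construct a smooth
curve $q$. For $t\ge0$ put
$q(t)=(c_\omega,e^{i\omega_1t},\dots,e^{i\omega_lt})$. For small $t<0$,
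multiply each $z_j$ by $1+e^{1/t}$. Continue backwards along an ascending
gradient line of $W_0$, smoothing the corner. Then $W_0\circ q$ has a
strictly negative derivative for $t<0$. Where $W_0\ge-3$, the curve is a
line parallel to $e_1$, which we call the axis.

Reparametrize $q$ so that $|\dot q|^2/2+W_0(q)=0$, and put
$\nu=-\ddot q-\p W_0(q)$. Then $\nu\perp\dot q$. Moreover $\nu$ vanishes
on the axis and for $t\ge0$.

The part of $q$ with $t\le2t_0$ is embedded if $t_0>0$ is small. Near it,
write $x=q(t)+\xi$ with $\xi\perp\dot q(t)$, and set
\[
 W=W_0+\theta(\xi/\zeta)\,\nu(t)\cdot\xi+\pi ,
\]
where the lens $\pi$ is centered on the axis. For $|\xi|\le\zeta$ and
beyond the lens, $W$ is given by a formula independent of $m$, and $q$ is
one of its trajectories.

The second term of $W$ changes the gradient by $O(|\nu(t)|+\zeta)$, and
changes its component along $\dot q$ by only $O(\zeta)$. Near $t=0$ the
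vector $\nu$ is small. For the other $t<0$, the component of $\p W_0$
along $\dot q$ is bounded away from zero. Hence
\[
 c\le|\p W|\le C,\qquad|\p^2W|\le C/\zeta .
\]

The function $W+x_1$ is supported in a fixed compact subset of
$\{x_1\ge1\}$. Repeat it periodically in $x'$, with a large fixed period,
and do this for every $m$. This defines $V$. On the modified region
$|\p V|$ is comparable to $M$, and $|\p^2V|\le CM^2/(m\zeta)\le CM^s$ by
the choice of $\eps$. So $V$ satisfies \eqref{H}.

Finally we record a non-return property. The curve $q|_{t<0}$ approaches
$\Gamma$ only as $t\to0$, and there its angular coordinates follow the
same linear flow as those of $q|_{t\ge0}$. By \eqref{dioph},
\begin{equation}\label{avoid}
 \operatorname{dist}\big(q(t),q(\{t'\le0\})\big)\ge cm^{-2p/l}
 \ge c\zeta^{1/2}\qquad(t_0\le t\le2m^p).
\end{equation}
So $W=Q$ within distance $\zeta$ of this part of $q$.

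\step{V} \emph{The trapped beam.} We return to the original variables.
Let $\Sigma$ be the set of points such that
\[
 \ell=\tfrac34m,\quad y_1>0,\quad|H_1|\le\tfrac14,\quad
 |y'|\le\tfrac12,\quad|x'|\le1,
\]
and such that $x'$ is within $r\lambda^{-2}/2$ of one of the axes. Let
$z(t)$ be the Hamiltonian trajectory starting at $z_0\in\Sigma$. Let $\T$
be the set swept out by these trajectories for
$0\le t\le t_*:=m^{-1-\eps}$. The corresponding scaled time is at most
$m^p$.

In scaled variables, $z_0$ is within $Cm^{-1/2}$ of the graph $y=\p S$.
The lens amplifies this error to at most
$Cm^{\eps/4-1/2}\le C\zeta^2$. So the trajectory leaves the lens within
$C\zeta^2$ of $(q,\dot q)$, up to a shift of time. It stays that close
along the guide, which it crosses in bounded scaled time. By
\eqref{avoid} it also stays that close afterwards, because the linear
flow of $Q$ is bounded.

In particular no trajectory returns to $\Sigma$ before time $t_*$. On
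$\T$ we have $|H|\le1$ and $cm\le|y|^2\le Cm$. The flux through $\Sigma$
is the measure $y_1dy_1dx'dy'=dH_1dx'dy'$, so Liouville's theorem gives
\begin{equation}\label{vol}
 |\T|\ge c\lambda^{-2(n-1)}m^{-1-\eps}.
\end{equation}

It remains to bound $u$ from below on $\T$. Fix $z(t)\in\T$, and let
$Z_\tau=(x_\tau,y_\tau)$ solve
\[
 dx_\tau=-y_\tau\,d\tau,\qquad
 dy_\tau=\p V(x_\tau)\,d\tau+\sqrt2\,dB_\tau,\qquad Z_0=z(t),
\]
where $B$ is a Brownian motion. We stop $Z$ if its scaled distance to
$z(t-\tau)$ reaches $\zeta/2$.

In scaled variables, the noise accumulated up to time $t_*$ has size
$(t_*/m)^{1/2}=m^{-1-\eps/2}$. In the harmonic region, the difference
$Z_\tau-z(t-\tau)$ is a bounded linear group applied to a martingale of
this size. Apply Doob's inequality there, and Gronwall's lemma on the
rest of the path, where the amplification is at most
$Ce^{C_1\lambda}=Cm^{\eps/4}$. With probability at least $1/2$, the
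scaled difference stays below $Cm^{-1-\eps/4}$ for all $\tau\le t$.

On this event the path is not stopped. Since the scaled error is
$o(1/m)$, we have $Z_t\in\Omega$. Also
$\int_0^t(1+|y_\tau|^2/4)\,d\tau\le Cmt_*\le C$.

The function $u$ is smooth by H\"ormander's theorem. It is nonnegative,
and $(-X+\Delta_y)u\le(1+|y|^2/4)u$. By It\^o's formula,
\[
 u(Z_\tau)\exp\Big(-\int_0^\tau(1+|y_{\tau'}|^2/4)\,d\tau'\Big)
\]
is a nonnegative supermartingale up to the stopping time. With
\eqref{low}, this gives $u(z(t))\ge cm^{-\eps}$. By \eqref{vol},
$\int_\T u^2\ge m^{-1-4\eps}$ for large $m$, and Lemma \ref{reduce}
completes the proof. \qed

\section{Proofs of Theorems \ref{counter} and \ref{compact}}\label{s6}

Conjugation by $e^{-V/2}$ turns the quadratic form of
$\Delta^{(0)}_{V/2}$ into $\int|\p\varphi|^2e^{-V}dx$ on
$L^2(e^{-V}dx)$. So compactness of its resolvent is unaffected by adding
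a bounded smooth function to $V$.

\subsection{Proof of Theorem \ref{counter}}
In (a) and (c), this observation compares the Witten Laplacian with a
harmonic oscillator, so its resolvent is compact. To show that the
resolvent of $P$ is not compact, we exhibit nonzero $u_k\in C_0^\infty$
with disjoint supports and $\norm{Pu_k}\le C\norm{u_k}$. Taking tensor
products with a fixed function gives the assertion about higher
dimensions.

(a) Let $x_k^3=(2k+1)\pi$ and $I_k=\{|x^3-x_k^3|<\pi\}$. On $I_k$ we have
$V-x_k^2=\cos(x^3)+o(1)$. Choose $\chi\in C_0^\infty((-2,1/2))$ equal to
$1$ on $[-3/2,0]$. For large $k$, the function
$u_k=1_{I_k}\chi(H-x_k^2)$ is smooth and satisfies $Xu_k=0$. Furthermore
$Nu_k$ is uniformly bounded, its support has measure at most $C|I_k|$,
and $\norm{u_k}^2\ge c|I_k|$.

(b) Write $V=\psi(x_1x_2)$ with $\psi(t)=t^2-t^3$. The one-dimensional
Witten Laplacian of $\psi$ has discrete spectrum. Its kernel is trivial,
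since $e^{-\psi/2}\notin L^2(\R)$. So it is bounded below by some $c>0$.
Rescaling $x_2$ for fixed $x_1$ gives
\[
 \int|(\p_{x_2}+\tfrac12\p_{x_2}V)\varphi|^2dx_2
 \ge c\,x_1^2\int|\varphi|^2dx_2 ,
\]
and the same holds with the variables exchanged. Thus
$\Delta^{(0)}_{V/2}\ge c|x|^2$. Together with local ellipticity, this
shows that its resolvent is compact.

Next let $h=y_2^2/2+\psi(x_1x_2)$ and
\[
 u_k=1_{|x_1x_2|<1/2}\;\theta(20h)\,\theta(x_1-5k)\,\theta(y_1).
\]
This function is smooth, because $\psi(\pm1/2)\ge1/8$. The part
$y_2\p_{x_2}-\p_{x_2}V\p_{y_2}$ of $X$ annihilates it. On its support,
$y$ is bounded and $\p_{x_1}h=\p_{x_1}V=x_2\psi'(x_1x_2)=O(1/k)$. Hence
$Pu_k$ is uniformly bounded. Its support has measure $O(1/k)$, while
$\norm{u_k}^2\ge c/k$.

(c) Take $W_0$ from Lemma \ref{plug} with $l=1$ and $\omega=1$, and let
$W_*=W_0+x_1$. The flow of $Q$ is $2\pi$-periodic. Average over one
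period a nonnegative bump concentrated near a point of the circular
orbit. We obtain $0\ne v\in C_0^\infty(\R^6)$ that is invariant under the
Hamiltonian flow of $W_0$.

Fix a large $\rho$, and put $M_k=4^k$, $p_k=-M_ke_1$ and
$r_k=\rho^2/M_k$. Summing over large $k$, define
\[
 V=\frac{|x|^2}2+\sum_k\Big(-\frac{|x-p_k|^2}2\,\theta(x-p_k)
 +\rho^2W_*\Big(\frac{x-p_k}{r_k}\Big)\Big).
\]
On $|x-p_k|\le1$ this equals $\rho^2W_0((x-p_k)/r_k)$ up to a constant.
There $|\p V|\ge cM_k$ and $|\p^2V|\le CM_k^2/\rho^2$. Elsewhere the
Hessian is bounded and $\p V=x+O(1)$. So $V$ has the stated properties
when $\rho$ is large.

The functions $u_k=v((x-p_k)/r_k,\,y/\rho)$ satisfy $Xu_k=0$ and
$\norm{Nu_k}=C_\rho\norm{u_k}$. They live where $f\ge cM_k$, on the
spatial scale $r_k\to0$. So they also contradict \eqref{est} for every
$\delta>0$. \qed

\subsection{Proof of Theorem \ref{compact}}
By \cite[Theorem 1.1]{HN}, two implications remain in each case. The
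growth condition must give compactness for $P$, and compactness for
$\Delta^{(0)}_{V/2}$ must give the growth condition.

For the first implication it is enough to prove
\begin{equation}\label{crit}
 \norm{\varrho u}\le C\E(u)\quad\text{for some $\varrho$ with}\quad
 \inf_y\varrho(x,y)\to\infty\ \text{ as }|x|\to\infty .
\end{equation}
Indeed, apply \eqref{m1} with $K=1$, $\kappa=1/3$ and $F$ a cutoff of
$\p V$. It shows that $\E(u)$ controls $\norm{\br{D_x}^{1/3}\chi u}$ for
each $\chi\in C_0^\infty(\R^n_x)$. It also controls $\norm{\Lambda u}$.
Then \eqref{crit}, \eqref{energy} and Rellich's theorem show that $D(P)$
embeds compactly in $L^2$.

(a) Choose $\rho$ as in Proposition \ref{weight}, tending to infinity so
slowly that $\rho^2\varpi$ is bounded. If $|\p V|\to\infty$, that
proposition gives \eqref{crit}.

Conversely, suppose that $f$ is bounded along a sequence $x_k\to\infty$.
Since $1/f$ is Lipschitz, $f$ is bounded on balls of a fixed radius about
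the $x_k$. Translates of one bump function to these balls have bounded
Witten energy. So the resolvent of $\Delta^{(0)}_{V/2}$ is not compact.

(b) We may assume $V\ge0$.

\step{I} Suppose that $\Delta^{(0)}_{V/2}$ has a compact resolvent, and
let $B\ge2$. Then $\int|\p\varphi|^2e^{-V}\ge2B\int|\varphi|^2e^{-V}$ for
all Lipschitz $\varphi$ with compact support outside a large ball. Let
$\mu_k$ be the integral of $e^{-V}$ over $\{k\le|x|\le k+1\}$. A
piecewise linear radial cutoff gives
\[
 2B\mu_k\le\mu_{k-1}+\mu_{k+1}\qquad\text{for large }k .
\]
If $\mu_{k+1}\ge B\mu_k$ for one such $k$, then by induction this holds
for all larger $k$. That is impossible, since $0<\mu_k\le Ck^{n-1}$.
Hence $\mu_{k-1}\ge B\mu_k$ for all large $k$. As $B$ is arbitrary,
$\mu_k$ decays faster than any exponential.

Suppose now that $V(x_j)\le C|x_j|$ along a sequence $x_j\to\infty$. If
$V$ is a polynomial of degree $d$, then $V\le C|x_j|$ on the ball of
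radius $|x_j|^{-d}$ about $x_j$. If $V$ is convex, the same holds on the
unit ball about $x_j/2$. Either case contradicts the decay of $\mu_k$.
Therefore $V(x)/|x|\to\infty$.

\step{II} Conversely, assume $V(x)/|x|\to\infty$. For every large
$\sigma$ there is a vector field $a=a_\sigma$ on the ball
$\{|x|\le\sigma^2\}$ such that $a(0)=0$, the Lipschitz constant of $a$ is
bounded independently of $\sigma$, and
\begin{equation}\label{euler}
 a\cdot\p V\ge-C\sigma^2\ \text{ if }V\le2\sigma^2,\qquad
 a\cdot\p V\ge\tfrac12\sigma^2\ \text{ if }|V-\sigma^2|\le4\sigma .
\end{equation}
For convex $V$ take $a=x$, and use $x\cdot\p V\ge V-V(0)$. For
polynomials this is Proposition \ref{field} below.

Put
\[
 L_\sigma=\sigma^{1/2}+\sup_{V\le2\sigma^2}|a_\sigma|,\qquad
 \rho_\sigma=(\sigma^2/L_\sigma)^{1/3}.
\]
Since $L_\sigma=o(\sigma^2)$, we have $\rho_\sigma\to\infty$. Also
$\rho_\sigma^2\le\sigma$. Choose $\chi\in C_0^\infty((-1,1))$ with
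$\chi\ge0$ whose integer translates sum to $1$. For large integers
$\sigma$ define a bounded version of the virial multiplier,
\[
 R_\sigma=\chi_\sigma\arctan\frac{a\cdot y}{\rho_\sigma L_\sigma},
 \qquad\chi_\sigma=\chi(\sqrt H-\sigma).
\]
On its support $V\le2\sigma^2$ and $|H-\sigma^2|\le3\sigma$. Since
$H\ge|y|^2/2$, we have $|R_\sigma|+|\p_yR_\sigma|\le C$. As
$X\chi_\sigma=0$,
\[
 -XR_\sigma=\chi_\sigma\,
 \frac{a\cdot\p V-\big((y\cdot\p_x)a\big)\cdot y}
 {\rho_\sigma L_\sigma\big(1+(a\cdot y/\rho_\sigma L_\sigma)^2\big)},
 \qquad\frac{\sigma^2}{\rho_\sigma L_\sigma}=\rho_\sigma^2 .
\]
If $|y|\le\rho_\sigma$, then $|V-\sigma^2|\le4\sigma$ on the support, and
we use the second inequality in \eqref{euler}. If $|y|\ge\rho_\sigma$, we
use the first. In both cases
\[
 -XR_\sigma\ge\chi_\sigma\big(\rho_\sigma^2/4-C|y|^2\big).
\]
At most two of the $R_\sigma$ are nonzero at any point. So Lemma
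\ref{mult} applies to $R=\sum R_\sigma$, with
$\varrho^2=\frac14\sum\chi_\sigma\rho_\sigma^2$. This weight tends to
infinity with $H$, and $H\ge V$. Hence \eqref{crit} holds. \qed

\section{Appendix: Lipschitz vector fields for polynomials}

We use Lipschitz stratifications. They were introduced by Mostowski
\cite{M}, and their existence in the real case is due to Parusi\'nski;
see \cite{P1}, in particular Proposition 1.5 there, and \cite{P2}. The
statement we need is as follows.

\emph{Every compact semialgebraic set $Y$ has a filtration by closed sets
$Y=Y^k\supset\dots\supset Y^0\supset Y^{-1}=\emptyset$, in which each
$Y^j\setminus Y^{j-1}$ is empty or a $j$-dimensional manifold, with the
following property. If $Y^{j-1}\subset Z\subset Y^j$ with $Z$ compact,
then every Lipschitz vector field on $Z$ that is tangent to the strata
extends to a Lipschitz vector field on $Y$ that is tangent to the
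strata.}

\begin{proposition}\label{field}
Let $V\ge0$ be a polynomial of degree $d$ with $V(x)/|x|\to\infty$. Then
vector fields $a_\sigma$ with the properties listed in \eqref{euler} and
just before it exist.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the finite set consisting of the polynomials
$\sigma^2+j\sigma$ with $|j|\le d+5$ and $j\sigma^2$ with $2\le j\le d+3$,
where $j$ is an integer. For large $\sigma$, their values are distinct,
differ from $V(0)$, and are at most $(d+3)\sigma^2$. Moreover
$\{V\le(d+3)\sigma^2\}\subset\{|x|\le\sigma^2\}$.

\step{A} We construct $a$ so that
\begin{equation}\label{tan}
 a\cdot\p V=\sigma p'(\sigma)\quad\text{on }\{V=p(\sigma)\},
 \qquad p\in\mathcal P .
\end{equation}
Put $\tau=1/\sigma$ and $z=\tau^4x$. For a small $\tau_0$, let $Y$
consist of the origin and all points $(z,\tau)$ with $0<\tau\le\tau_0$
such that $x=0$ or $V(x)=p(\sigma)$ for some $p\in\mathcal P$. On $Y$ we
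have $|z|\le\tau^2$, so $Y$ is compact and semialgebraic. For $\tau>0$ it
is the disjoint union of relatively closed pieces: the axis $\{z=0\}$,
and one piece for each $p$.

Stratify $Y$ as above. The axis lies in $Y^1$, and $Y^0$ is finite.
Choose $\tau_1$ so small that the segment $\{z=0,\ 0<\tau\le\tau_1\}$
misses $Y^0$. Define a vector field to be $\tau\p_\tau$ on this segment,
and zero at the origin and on $Y^0$. Extend it to a Lipschitz field on
$Y$ tangent to the strata, and then to a Lipschitz field $(v,v_0)$ on
$\R^n\times\R$.

For $|z|\le\tau^2$ and small $\tau$, we have $|v|\le C|z|$ and
$|v_0-\tau|\le C\tau^2$. So $b=\tau v/v_0$ vanishes at $z=0$ and is
Lipschitz in $z$ on this ball, uniformly in $\tau$. The vector $(b,\tau)$
is tangent to the strata. In the coordinates $(x,\sigma)$ it equals
$-(a,\sigma)$, where
\[
 a(x)=4x-\tau^{-4}b(\tau^4x).
\]
This field vanishes at $0$ and is uniformly Lipschitz on
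$\{|x|\le\sigma^2\}$. Near a point of the piece corresponding to $p$, the
function $V(x)-p(\sigma)$ vanishes on the stratum through that point.
Differentiating it along $(a,\sigma)$ gives \eqref{tan}.

\step{B} We pass from these level sets to the regions between them. Fix
$x_0$, and treat two cases together:
\begin{itemize}
\item $|V(x_0)-\sigma^2|\le4\sigma$, with $D=\sigma$ and $e=2\sigma^2$;
\item $V(x_0)\le2\sigma^2$, with $D=\sigma^2$ and $e=0$.
\end{itemize}
Let $r$ be the smallest radius for which the maximum of $|V-V(x_0)|$ on
the closed ball $B(x_0,r)$ equals $(d+1)D$. This ball lies in
$\{|x|\le\sigma^2\}$. By equivalence of norms on polynomials of degree at
most $d$, we have $|\p V|\le CD/r$ on it.

Consider the radius from $x_0$ to a point where the maximum is attained.
Along it, $V$ takes $d$ values $p_i(\sigma)$, with $p_i\in\mathcal P$,
that are at least $D$ apart and satisfy $|\sigma p_i'(\sigma)-e|\le CD$.
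In the second case we use here that $V\ge0$, so that $V$ must rise by
$(d+1)D$. The corresponding points $x_1,\dots,x_d$ are at least $r/C$
apart.

The polynomial $g(x)=a(x_0)\cdot\p V(x)-e$ has degree at most $d-1$. By
\eqref{tan},
\[
 |g(x_i)|\le|a(x_0)-a(x_i)|\,|\p V(x_i)|+CD\le CD .
\]
Lagrange interpolation along the radius gives $|g(x_0)|\le CD$. Thus
$a\cdot\p V=2\sigma^2+O(\sigma)$ in the first case, and
$a\cdot\p V=O(\sigma^2)$ in the second. This proves \eqref{euler}.
\end{proof}

\end{document}
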